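\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\var}{var}

\begin{document}
\title{Lagrangian Chaos Implies Residual Diffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A particle is carried by a smooth, periodic, incompressible flow and perturbed by a noise of size~$\eps$. We prove that its effective diffusivity stays bounded away from~$0$ as $\eps\to0$, provided the flow has nonzero Lyapunov exponents on a set of positive volume and the particles starting in this set are not confined. For time periodic flows in two dimensions, and steady flows in three, the first condition says that the metric entropy is positive. We assume neither ergodicity nor any rate of mixing. We also show that the lower limit of the effective diffusivity is at least the noiseless diffusivity of the chaotic region. The same results hold for noisy maps. They apply to the standard map at every large parameter for which its Lyapunov exponent has the expected size.
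\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
We study two models of transport with small noise in $\R^d$, $d\ge2$. The first is the diffusion
\begin{equation}\label{e:sde}
 dX_t=u(t,X_t)\,dt+\eps\,dW_t\,,
\end{equation}
where $u$ is smooth, divergence free, $\Z^d$ periodic in space, and either steady or $1$-periodic in time. The second is the Markov chain
\begin{equation}\label{e:chain}
 X_{n+1}=\varphi(X_n)+\eps\xi_{n+1}\,,
\end{equation}
where the $\xi_n$ are independent standard Gaussians and $\varphi$ is a smooth volume preserving diffeomorphism of $\R^d$ that induces a diffeomorphism of $\T^d$. The \emph{effective diffusivity} in the direction $v\in\R^d$ is
\[
 D^\eps(v)=\lim_{t\to\infty}\frac{\var(v\cdot X_t)}{t}\,.
\]
For \eqref{e:chain} we only allow those $v$ for which $v\cdot(\varphi(x)-x)$ is periodic. The limit exists, and is the same for all initial distributions of finite variance.

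It has long been expected that chaos in the noiseless dynamics prevents $D^\eps$ from vanishing with $\eps$. This effect is called \emph{residual diffusivity}. We prove it here, with chaos understood in the sense of Lyapunov exponents.

Let $\Phi_t$ be the noiseless dynamics on the torus $M=\T^m$. For steady $u$ it is the flow of $U=u$ on $\T^d$. For time periodic $u$ it is the flow of $U=(u,1)$ on $\T^{d+1}$. For \eqref{e:chain} it consists of the iterates of $\varphi$ on $\T^d$. Let $g$ be the function $v\cdot u$, or $v\cdot(\varphi(x)-x)$, minus its mean over $M$, and put
\begin{equation}\label{e:S}
 S_t(x)=\int_0^t g(\Phi_sx)\,ds\,,
\end{equation}
with a sum in discrete time. This is the displacement of a noiseless particle in the direction $v$, relative to the mean drift.

The \emph{chaotic region} $H\subset M$ is the set of points whose Lyapunov exponents are all nonzero, except, in continuous time, for a simple zero exponent in the direction of $U\neq0$. The exponents sum to zero. So for time periodic planar flows, steady flows in three dimensions, and planar maps, $H$ is just the set where the top exponent is positive. In these three cases Pesin's formula shows that $H$ has positive volume exactly when the metric entropy is positive.

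We say the direction $v$ is \emph{confined} if $S_t$ is bounded in probability on $H$, that is, if
\[
 \lim_{R\to\infty}\,\sup_{t\ge0}\,\bigl|\{x\in H:\abs{S_t(x)}>R\}\bigr|=0\,.
\]

\begin{theorem}\label{t:main}
If $v$ is not confined, then
\[
 \liminf_{\eps\to0}D^\eps(v)>0\,.
\]
If no $v\ne0$ is confined, then there is $c>0$ such that $D^\eps(v)\ge c\abs v^2$ for all $v$ and all sufficiently small $\eps$.
\end{theorem}

Nothing is assumed about the complement of $H$, which may contain invariant tori and have almost full measure. Our second result says that the noise cannot reduce the diffusivity produced by the chaotic region.

\begin{theorem}\label{t:sharp}
For every $v$,
\begin{equation}\label{e:sharp}
 \liminf_{\eps\to0}D^\eps(v)\ \ge\ \lim_{R\to\infty}\,\liminf_{t\to\infty}\int_H\min\Bigl(R,\frac{S_t^2}{t}\Bigr)\,dx\,.
\end{equation}
\end{theorem}

For example, suppose $H$ has full measure and $S_t/\sqrt t$ converges in law to a centered Gaussian of variance $\sigma^2$. Then the right side of \eqref{e:sharp} is $\sigma^2$, the value one obtains by exchanging the limits $\eps\to0$ and $t\to\infty$.

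Confinement is ruled out by ergodicity on a torus with doubled periods.

\begin{corollary}\label{c:ergodic}
In \eqref{e:sde}, let $u$ be time periodic, or steady with mean zero. Suppose $H$ contains an invariant set of positive volume whose preimage in $\R^m/2\Z^m$ is ergodic for the flow of $U$. Then $D^\eps(v)\ge c\abs v^2$ for some $c>0$, all $v$, and all sufficiently small $\eps$.
\end{corollary}

For a time periodic planar flow of positive entropy, it is enough that the time two map be topologically transitive on $\R^2/2\Z^2$. Indeed, such a map has at most one hyperbolic ergodic component of positive area \cite{HHTU}. Examples come from the smooth models of pseudo-Anosov maps of a punctured torus \cite{GK}.

Confinement can also be ruled out for the standard map
\begin{equation}\label{e:std}
 \varphi(q,p)=\bigl(q+p+k\sin2\pi q,\ p+k\sin2\pi q\bigr)\,.
\end{equation}

\begin{theorem}\label{t:std}
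There is $k_0$ with the following property. Let $k\ge k_0$, and suppose the top Lyapunov exponent of \eqref{e:std} exceeds $0.99\ln k$ on a set of positive area. Then the effective diffusivity of the momentum $p$ in \eqref{e:chain} is bounded away from $0$ as $\eps\to0$.
\end{theorem}

The exponent is expected to be close to $\ln(\pi k)$. Two recent preprints \cite{OAI,Sli} prove that the entropy is positive for all large $k$. As we understand it, the main estimate of the second one (Proposition~6.1 there) gives an entropy of at least $\ln k-C$, which would verify our hypothesis for every large $k$. We have not checked that argument, and so we keep the exponent bound as a hypothesis.

\begin{remark}
Some condition excluding confinement is necessary. If $u$ is supported in a ball inside the period cell, then $D^\eps(v)=O(\eps^2)$, and such a flow can have positive entropy \cite{Kat79}.
\end{remark}

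\begin{remark}
We prove only lower bounds. Residual diffusivity is often taken to include an upper bound as well, but this does not follow from chaos. An island that travels relative to the mean drift makes $D^\eps$ of order $\eps^{-2}$ \cite{MBW}. Theorem~\ref{t:sharp} gives a second obstruction: if $\abs{S_t}/\sqrt t\to\infty$ in probability on a subset of $H$ of positive volume, then $D^\eps(v)\to\infty$.
\end{remark}

\subsection{Motivation and literature review}
The idea that stirring produces a diffusivity independent of the molecular one goes back to Taylor \cite{Tay}. For fixed $\eps$ the effective diffusivity is given by a cell problem \cite{BLP}. Its behavior as $\eps\to0$ is understood for integrable flows. For cellular flows, for instance, it is of order $\eps$ \cite{FP,Kor}. For chaotic periodic flows a nonzero limit has been predicted and observed numerically \cite{BCVV,MK,WXZ}. For the standard map the question goes back to Rechester and White \cite{RW}.

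The closest rigorous results are those of Iyer and Nolen \cite{IN}, and of Cooperman, Iyer and Nolen \cite{CIN}. The first paper proves a positive lower bound for \eqref{e:chain} when $\varphi$ comes from a piecewise affine expanding Bernoulli map. The second computes the limit for exponentially mixing expanding Bernoulli maps, and conjectures that for mixing maps the limits $\eps\to0$ and $t\to\infty$ commute. Both papers rely on the independence supplied by the Bernoulli structure, and both name the problem for flows as their motivation. Their maps are not invertible, so their theorems are not special cases of ours. Theorem~\ref{t:sharp} proves one inequality in the conjecture of \cite{CIN} for smooth systems with nonzero exponents, whenever the noiseless central limit theorem holds with convergence of the variance.

Some special exponentially mixing flows are now known \cite{ELM,JZ}. The flows in the numerical studies, however, typically show a chaotic sea together with islands. Such a flow is not ergodic, and trajectories in the sea can stick to the islands for a long time. This is why we avoid all mixing assumptions.

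The difficulty is that Lyapunov exponents only control the noisy motion for times of order $\ell=\abs{\ln\eps}$, while $D^\eps$ is an infinite time quantity. As in \cite{IN}, we connect the two through a corrector $\chi$ \cite{KV}. Adding $\chi$ to the displacement produces a martingale whose variance at \emph{every} time $t$ is $tD^\eps$. We then prove three facts.

First, for any constant $B$, noisy paths of duration $B\ell$ can be shadowed by true orbits in an almost measure preserving way. Second, if $D^\eps$ is bounded, then $\chi$ oscillates by at most $O(\sqrt\ell)$ on each ergodic component of $H$. At time $t=B\ell$ with $B$ large the corrector is therefore negligible compared to $\sqrt t$, and this gives Theorem~\ref{t:sharp}. Third, on each component the noiseless displacement is either bounded in probability or spreads at least like $\sqrt t$. This gives Theorem~\ref{t:main}.

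Several ingredients have earlier sources. Shadowing by a right inverse of the linearized equation is standard \cite{CP}, and shadowing was used to study small noise in uniformly hyperbolic systems by Kifer \cite{Kif}. Our way of following the volume is in the spirit of Moser's deformation argument \cite{Mos}. The second fact is a quantitative form of Hopf's argument for ergodicity. For the third we insert a fixed loop into an orbit, as in Kesten's pattern theorem \cite{Kes}, and sum by parts as in Stein's method \cite{Ste}. For surface diffeomorphisms, a related dichotomy should also follow from the Young towers of \cite{CLP} and the results of \cite{Gou}. Our argument uses no tower, and covers flows with stagnation points in any dimension.

\subsection*{Plan of this paper}
Section~\ref{s:pesin} collects the Pesin theory we use. Section~\ref{s:lower} states the three facts above and deduces Theorems~\ref{t:main} and~\ref{t:sharp}. The three facts are proved in Sections~\ref{s:shadow}, \ref{s:hopf} and~\ref{s:dich}. Section~\ref{s:conf} proves Corollary~\ref{c:ergodic} and Theorem~\ref{t:std}.

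\section{The chaotic region}\label{s:pesin}

Throughout, $f=\Phi_1$ and $\abs A$ is the Lebesgue measure of $A$. The constants $C,c>0$ may change from line to line, and never depend on $\eps$. We write the arguments for flows. They cover \eqref{e:chain} under the following conventions: times are integers, $\int_a^b dt$ is the sum over $a\le t<b$, and the flow direction is absent, so that the objects $E^c$, $\omega$ and $\theta$ below are zero.

By Pesin's theorem \cite{Pes,BP}, $H$ is, up to a null set, a countable union of ergodic components of positive volume. Fix such a component $\Lambda$. We take $\Lambda$ to be the set of all points whose forward time averages converge to the normalized volume on this component. In particular, $\Lambda$ contains every point whose forward orbit is asymptotic to an orbit in $\Lambda$.

\subsection{Pesin blocks}
Let $0<\eta\ll\lambda$. Consider a point $x$ with a splitting $\R^m=E^s\oplus E^c\oplus E^u$, where $E^c=\R U(x)$ and $U(x)\ne0$. Transport the splitting along the orbit by $D\Phi_t$. Let $\Pi^s,\Pi^c,\Pi^u$ be the projections, and write $\Pi^cw=\omega(w)U$. Define
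\begin{align*}
 \kappa(x)&=\max\Bigl\{1,\ \abs{\omega_x},\ \sup_{r\ge0}e^{\lambda r}\norm{D\Phi_r\Pi^s_x},\ \sup_{r\ge0}e^{\lambda r}\norm{D\Phi_{-r}\Pi^u_x}\Bigr\}\,,\\
 K(x)&=\sup_{t\in\R}e^{-\eta\abs t}\kappa(\Phi_tx)\,.
\end{align*}
At most one splitting makes $K(x)$ finite. If there is none, we set $K(x)=\infty$. The \emph{Pesin blocks} $P_L=\{K\le L\}$ are compact, and almost every point of $P_L$ lies in $H$.

Note that $K(x)$ is a supremum over pairs $(t,r)$, where we assign $r=0$ to the first two terms in $\kappa$. Let $\nu(x)$ be the least value of $\abs t+r$ at which this supremum is attained, with $\nu(x)=\infty$ if it is not attained.

\begin{lemma}\label{l:nu}
We can choose $\lambda$ and $\eta$, with $\eta$ as small as we like, so that $K<\infty$ almost everywhere on $\Lambda$ and $\int_{P_L}\nu\,dx<\infty$ for every $L$.
\end{lemma}

\begin{proof}
Let the nonzero exponents on $\Lambda$ exceed $2\lambda_0$ in modulus, and let $\eta_0\ll\lambda_0$. For $s\in[0,\eta_0/2]$ define $K_s$ and $\nu_s$ using $(\lambda,\eta)=(\lambda_0+s,\eta_0-s)$. By Oseledets' theorem, $K_s<\infty$ almost everywhere on $\Lambda$.

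The function $s\mapsto\ln K_s(x)$ is nonnegative, and is a supremum of affine functions with slopes $\abs t+r$. If it is finite at some $s'>s$, then the supremum at $s$ is attained and $\nu_s(x)$ is at most the right derivative at $s$. Hence
\[
 \int_0^{\eta_0/2}\nu_s(x)\,\one_{\{K_s(x)\le L\}}\,ds\le\ln L
\]
for every $x$. By Fubini's theorem almost every $s$ works for all integers $L$.
\end{proof}

We fix these parameters. Write $J_t(x)=\abs{\det D\Phi_t|_{E^u(x)}}$, so that $\ln J_t=\int_0^tq\circ\Phi_s\,ds$, where $q(x)$ is a smooth function of the pair $(x,E^u(x))$. We use the following standard facts \cite{Pes,PS,LY,BP}. The constants in them depend on $L$.

\begin{enumerate}[(P1)]
\item The splitting is H\"older continuous on $P_L$.
\item Each $x\in P_L$ has a local stable manifold $W^s(x)$. It is a graph of uniform size and bounded $C^2$ norm over a ball in $E^s(x)$, and is tangent to $E^s(x)$ at $x$. For $y\in W^s(x)$ and $t\ge0$ we have $\abs{\Phi_ty-\Phi_tx}\le Ce^{-\lambda t/2}\abs{y-x}$. The same holds for $W^u(x)$ with time reversed. We write $W^{cs}(x)$ for the union of the discs $\Phi_\theta W^s(x)$ over small $\theta$.
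\item Let $Q\subset P_L$ be compact and contained in a small ball. Inside this ball the discs $W^u(x)$, $x\in Q$, are pairwise equal or disjoint. The conditional measures of Lebesgue measure on them have positive densities $\varrho$ with respect to the volume of the discs, and
\[
 \frac{\varrho(y)}{\varrho(x)}=\exp\int_{-\infty}^0\bigl(q(\Phi_tx)-q(\Phi_ty)\bigr)\,dt\,.
\]
\item The holonomy along the discs $W^{cs}(x)$, $x\in Q$, between two smooth transversals is absolutely continuous, as is its inverse. Suppose the transversals are unstable discs, and the holonomy sends $x$ to $y$, where $\Phi_\theta y\in W^s(x)$. Then its Jacobian at $x$ is $\lim_{t\to\infty}J_t(x)/J_{t+\theta}(y)$.
\end{enumerate}

\subsection{Gluing orbits}
The next lemma joins the past of one orbit to the future of another. It is a version of the usual local product structure. We include a proof because we need the glued orbit to lie in a block with the same $\lambda$ and $\eta$.

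\begin{lemma}\label{l:glue}
For each $L$ there are constants $r_L,\rho,C>0$ with the following property. To all $a,b\in P_L$ with $\abs{a-b}\le r_L$ one can associate a point $z=[a,b]$ and a time $\theta=\theta(a,b)$, with $\abs\theta\le C\abs{a-b}$. Put
\[
 (p_t,z_t)=(\Phi_ta,\Phi_tz)\ \text{ for }t<0\,,\qquad (p_t,z_t)=(\Phi_tb,\Phi_{t+\theta}z)\ \text{ for }t\ge0\,.
\]
Then the following hold.
\begin{enumerate}[(1)]
\item $z\in W^u(a)$, $\Phi_\theta z\in W^s(b)$, and $\abs{z_t-p_t}\le C\abs{a-b}e^{-\lambda\abs t/2}$.
\item $(z,\theta)$ is the only pair with $\abs\theta\le\rho$ and $\abs{z_t-p_t}\le\rho e^{-\lambda\abs t/4}$ for all $t$.
\item $K(z_t)\le CK(p_t)$, and the splittings at $z_t$ and $p_t$ differ by at most $Ce^{-\lambda\abs t/4}$.
\item $[a,b]$ and $\theta(a,b)$ are H\"older continuous in $(a,b)$.
\item If $a,b$ are independent and uniformly distributed on a subset of $P_L$ of positive volume and small diameter, then $z$ and $\Phi_\theta z$ have absolutely continuous laws.
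\end{enumerate}
\end{lemma}

\begin{proof}
By (P1) and (P2), the discs $W^u(a)$ and $W^{cs}(b)$ are uniformly transverse and meet in exactly one point $z$. This gives (1). For the remaining parts we use the adapted norms
\[
 \abs w_x=\max\Bigl\{\abs{\omega_x(w)},\ \sup_{r\ge0}e^{\lambda r}\abs{D\Phi_r\Pi^sw},\ \sup_{r\ge0}e^{\lambda r}\abs{D\Phi_{-r}\Pi^uw}\Bigr\}\,,
\]
which satisfy $c\abs w\le\abs w_x\le\kappa(x)\abs w$. In these norms $Df$ is an isometry on $E^c$, contracts $E^s$ by at least $e^{-\lambda}$, and expands $E^u$ by at least $e^\lambda$.

\emph{Parts (2) and (4).} Suppose the orbits of $y$ and $y'$ stay within $\rho e^{-\lambda j/4}$ of $f^jb$ for $0\le j\le n$, and $\Pi^s_b(y-y')=0$. The vectors $w_j=f^jy-f^jy'$ evolve by matrices within $CL\rho$ of $Df(f^jb)$ in the adapted norms. For small $\rho$ they therefore stay in the cone $\abs{\Pi^sw}_x\le\abs{w-\Pi^sw}_x$, and lose at most a factor $e^{-\lambda/16}$ in each step. Hence
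\[
 \abs{y-y'}\le Ce^{\lambda n/16}\abs{w_n}_{f^nb}\le Ce^{-\lambda n/8}\,.
\]
Taking $y'\in W^s(b)$ and $n=\infty$ shows that $y\in W^s(b)$. Together with the same statement for $W^u(a)$, this gives (2). Taking $y\in W^s(b)$, $y'\in W^s(b')$ and $n\approx c\abs{\ln\abs{b-b'}}$ shows that the stable discs depend on their base points in a H\"older way, in the $C^0$ distance. So do the unstable discs, and (4) follows by transversality.

\emph{Part (3).} For $j\in\Z$ let $B_j$ be the derivative of the time map taking $z_j$ to $z_{j+1}$, and let $A_j=Df(p_j)$. Using (P1), compose $A_{-1}$ with a matrix close to the identity that takes the splitting at $a$ to that at $b$, and $U(a)$ to $U(b)$. The cocycle $A$ then preserves the splittings along $(p_j)$. In the adapted norms at the points $p_j$ it has the rates above, up to a single factor $CL$ from the junction. In the same norms $\norm{B_j-A_j}\le\delta e^{-\lambda\abs j/3}$, where $\delta\to0$ as $r_L\to0$.

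Each of the cocycles $e^{\pm\lambda/2}A$ has an exponential dichotomy, with a Green's function satisfying $\norm{G(i,j)}\le Ce^{-\lambda\abs{i-j}/2}$. The Green's function of $e^{\pm\lambda/2}B$ solves $\tilde G=G+e^{\pm\lambda/2}G(B-A)\tilde G$. The perturbation is summable and small, so the Neumann series shows that $\tilde G$ obeys the same bound with a larger $C$ (compare \cite{Cop}). The equation then gives $\norm{\tilde G(j,j)-G(j,j)}\le Ce^{-\lambda\abs j/3}$.

We thus obtain stable and unstable projections for $B$, with the same rate $\lambda$, which are exponentially close to those for $A$. The solution $U(z_j)$ has adapted norm between $1/2$ and $2$, so it spans the remaining direction. Returning to the Euclidean norm, we get the claim about the splittings and the bound $\kappa(z_t)\le C\kappa(p_t)$. Since $K(a),K(b)\le L$, this implies $K(z_t)\le CK(p_t)$.

\emph{Part (5).} By (P3), a null set meets $W^u(a)$ in a set of zero disc volume for almost every $a$. By (P4) and Fubini's theorem, almost no $b$ has $[a,b]$ in that set. The claim for $\Phi_\theta z$ follows by reversing time.
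\end{proof}

By (2), the definitions of $[a,b]$ for two values of $L$ agree when $a$ and $b$ are close enough.

\section{Proof of the lower bounds (Theorems~\ref{t:main} and~\ref{t:sharp})}\label{s:lower}

\subsection{The corrector}
Let $Y$ be the noisy process on $M$. It is the projection of $X$, together with the time coordinate when $u$ is time periodic. It preserves Lebesgue measure. In discrete time we write $W_n=\xi_1+\dots+\xi_n$.

\begin{lemma}\label{l:corr}
For every $v$ and $\eps\in(0,1]$ there is a smooth function $\chi$ on $M$ such that
\begin{equation}\label{e:N}
 N_t=\int_0^tg(Y_s)\,ds+\eps\,v\cdot W_t+\chi(Y_t)-\chi(Y_0)
\end{equation}
is a martingale. If $Y_0$ is uniform and independent of $W$, then $\E N_t^2=tD^\eps(v)$. Moreover,
\begin{equation}\label{e:chi}
 \eps\norm{\nabla\chi}_{L^2}+\Bigl\|\sup_{\abs s\le1}\abs{\chi\circ\Phi_s-\chi}\Bigr\|_{L^2}\le C\bigl(\abs v+D^\eps(v)^{1/2}\bigr)\,.
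\end{equation}
\end{lemma}

\begin{proof}
The first two statements are classical \cite{BLP,KV}, and we only prove \eqref{e:chi}. Write $D=D^\eps(v)$.

In continuous time $\chi$ solves $U\cdot\nabla\chi+\frac{\eps^2}2\Delta_x\chi=-g$, and $D=\eps^2\norm w_{L^2}^2$ with $w=v+\nabla_x\chi$. Differentiating the equation in $x_i$, multiplying by $w_i$ and integrating gives
\[
 \frac{\eps^2}2\norm{\nabla_xw}_{L^2}^2=\sum_{i,j}\int_Mw_i\,\partial_iu_j\,w_j\le C\norm w_{L^2}^2\,.
\]
Hence $\eps^2\norm{\Delta_x\chi}_{L^2}\le CD^{1/2}$. The equation now bounds $U\cdot\nabla\chi$ in $L^2$ by the right side of \eqref{e:chi}. This controls the second term in \eqref{e:chi}. It also controls the derivative of $\chi$ in the time coordinate, if there is one.

In discrete time $\chi=g+\chi_1\circ f$, where $\chi_1(y)=\E\chi(y+\eps\xi)$, and
\[
 D=\int_M\var\bigl(\eps v\cdot\xi+\chi(y+\eps\xi)\bigr)\,dy\ge\eps^2\norm{v+\nabla\chi_1}_{L^2}^2\,.
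\]
The inequality comes from projecting onto linear functions of $\xi$. This bounds $\eps\nabla\chi$. The second term is bounded because $\chi-\chi\circ f=g+(\chi_1-\chi)\circ f$ and $\norm{\chi_1-\chi}_{L^2}\le C\eps\norm{\nabla\chi}_{L^2}$.
\end{proof}

\subsection{Three propositions}
Until the end of Section~\ref{s:hopf} we fix a sequence $\eps\to0$ and vectors $v_\eps\to v$ such that
\begin{equation}\label{e:standing}
 D^\eps(v_\eps)\to D_*<\infty\,.
\end{equation}
Let $\chi$ be the corrector for $v_\eps$, and let $S^\eps_t$ be the displacement \eqref{e:S} in the direction $v_\eps$. Put
\[
 \ell=\abs{\ln\eps}\,,\qquad\Delta_t=S^\eps_t+\chi\circ\Phi_t-\chi\,.
\]
We write $F_\eps=O_P(b_\eps)$ if $\lim_{R\to\infty}\limsup_{\eps\to0}\Prob(\abs{F_\eps}>Rb_\eps)=0$. For functions on a subset of $M$ this refers to Lebesgue measure. Such a bound persists if Lebesgue measure is replaced by a family of measures with uniformly integrable densities.

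The first proposition transfers the martingale identity to true orbits.

\begin{proposition}\label{p:transfer}
Let $t=t_\eps$ be integers with $t\to\infty$ and $t=O(\ell)$. Then for every $R$,
\[
 \limsup_{\eps\to0}\int_H\min\Bigl(R,\frac{\Delta_t^2}t\Bigr)\,dx\le D_*\,.
\]
In particular, $\Delta_t=O_P(\sqrt t)$ on $H$.
\end{proposition}

The second bounds the oscillation of the corrector.

\begin{proposition}\label{p:hopf}
There are functions $\bar\chi=\bar\chi_\eps$, constant on each ergodic component of $H$, such that $\chi-\bar\chi=O_P(\sqrt\ell)$ on $H$.
\end{proposition}

The third involves no noise. In it, $S^g_t$ denotes the integral \eqref{e:S} for an arbitrary $g\in C^1(M)$.

\begin{proposition}\label{p:dich}
Let $\Lambda$ be an ergodic component of $H$, and let $g\in C^1(M)$. Then one of the following holds.
\begin{enumerate}[(a)]
\item There is a measurable function $h$ such that $S^g_t=h-h\circ\Phi_t$ for all $t$, on an invariant subset of $\Lambda$ of full measure.
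\item There is $C$ such that whenever $\delta>0$, $t_j\to\infty$ and $g_j\to g$ in $C^1$,
\[
 \limsup_{j\to\infty}\bigl|\{x\in\Lambda:\abs{S^{g_j}_{t_j}(x)}\le\delta\sqrt{t_j}\}\bigr|\le C\delta\,.
\]
\end{enumerate}
\end{proposition}

In case (a) the family $S^g_t$ is bounded in probability on $\Lambda$, and in case (b) it is not.

\subsection{Proof of Theorems~\ref{t:main} and~\ref{t:sharp}}
Assume \eqref{e:standing}, and fix $R$. The quantity $\norm F_R=(\int_H\min(R,F^2)\,dx)^{1/2}$ satisfies the triangle inequality and is invariant under $\Phi_t$. Let $t=\lceil B\ell\rceil$. Since $\bar\chi$ is invariant,
\[
 S^\eps_t=\Delta_t-(\chi-\bar\chi)\circ\Phi_t+(\chi-\bar\chi)\,.
\]
Proposition~\ref{p:transfer} therefore gives
\[
 \limsup_{\eps\to0}\Bigl\|\frac{S^\eps_t}{\sqrt t}\Bigr\|_R\le D_*^{1/2}+2\limsup_{\eps\to0}\Bigl\|\frac{\chi-\bar\chi}{\sqrt{B\ell}}\Bigr\|_R\,.
\]
By Proposition~\ref{p:hopf} the last term vanishes as $B\to\infty$. We can thus choose $\eps_j\to0$ and $t_j\to\infty$ such that
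\begin{equation}\label{e:key}
 \limsup_{j\to\infty}\int_H\min\Bigl(R,\frac{(S^{\eps_j}_{t_j})^2}{t_j}\Bigr)\,dx\le D_*\,.
\end{equation}

To prove Theorem~\ref{t:sharp} we may assume the left side of \eqref{e:sharp} is finite. Take $v_\eps=v$ and a sequence along which the lower limit is attained. Then \eqref{e:key} gives \eqref{e:sharp}.

To prove Theorem~\ref{t:main}, suppose \eqref{e:standing} holds with $D_*=0$. By \eqref{e:key}, $S^{\eps_j}_{t_j}/\sqrt{t_j}\to0$ in measure on $H$. So alternative (b) of Proposition~\ref{p:dich} fails on every component, and (a) holds on every component. There are countably many components, and hence $v$ is confined. Taking $v_\eps=v$ proves the first assertion. If the second assertion failed, we could take $v_\eps$ to be a convergent sequence of unit vectors, and its limit would be confined. \qed

\section{Shadowing noisy paths (Proposition~\ref{p:transfer})}\label{s:shadow}

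Extend the noise to negative times. For $j\in\Z$ and $s\in[0,1]$, let $f_{j,s}\colon M\to M$ be the solution map from time $j$ to time $j+1$ when the noise has amplitude $s\eps$. These are volume preserving diffeomorphisms, and $f_{j,0}=f$. Let $b_j=\sup_{0\le t\le1}\abs{W_{j+t}-W_j}$. If $\eps b_j\le1$, then
\begin{equation}\label{e:maps}
 \norm{f_{j,s}}_{C^2}\le C\,,\qquad\norm{\partial_sf_{j,s}}_{C^1}\le C\eps b_j\,.
\end{equation}
For \eqref{e:chain} this is clear. For \eqref{e:sde} it follows from the ordinary differential equation satisfied by $X-s\eps W$.

\subsection{An almost measure preserving coupling}
The following lemma requires no hyperbolicity.

\begin{lemma}\label{l:shadow}
Let $n=O(\ell)$, and let $Z$ be uniform on $M$ and independent of $W$. There is an event $\mathcal G$ with $\Prob(\mathcal G)\to1$, and a random point $Y_0$, with the following properties. On $\mathcal G$ the noisy orbit $Y_{j+1}=f_{j,1}(Y_j)$ satisfies
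\[
 \abs{Y_j-f^jZ}\le\eps^{4/5}\quad\text{and}\quad b_j\le\ell\qquad\text{for }\abs j\le n\,.
\]
Moreover, for every measurable $\Xi\ge0$,
\begin{equation}\label{e:dom}
 \E\bigl[\one_{\mathcal G}\,\Xi(Y_0,W)\bigr]\le(1+o(1))\,\E\,\Xi(Z,W)\,.
\end{equation}
\end{lemma}

\begin{proof}
With probability tending to $1$ we have $b_j\le\ell$ for all $\abs j\le n$. Fix such a realization of the noise. On the space of paths $\mathbf x=(x_{-n},\dots,x_n)\in M^{2n+1}$, define
\[
 F_s(\mathbf x)=\bigl(x_{j+1}-f_{j,s}(x_j)\bigr)_{-n\le j<n}\in M^{2n}\,.
\]
The map $\mathbf x\mapsto(x_0,F_s(\mathbf x))$ is a volume preserving diffeomorphism of $M^{2n+1}$. In particular $DF_s$ is onto. Let $\beta_s(\mathbf x)>0$ be its smallest singular value, for the Euclidean norms.

Write $\mathbf x(z)=(f^jz)_{\abs j\le n}$. We first show that the open set
\[
 Q=\{z\in M:\beta_0(\mathbf x(z))>2\eps^{1/10}\}
\]
has measure tending to $1$. Let $\Pi^-$ and $\Pi^+$ be the projections onto the sums of the Oseledets spaces with nonpositive and with positive exponents. For almost every $z$ and every $\gamma>0$,
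\[
 \norm{Df^i\Pi^-(f^jz)}+\norm{Df^{-i}\Pi^+(f^jz)}\le C(z,\gamma)e^{\gamma(i+\abs j)}\qquad(i\ge0,\ j\in\Z)\,.
\]
The equation $w_{j+1}-Df(f^jz)w_j=y_j$ is solved by
\[
 w_j=\sum_{i<j}Df^{j-i-1}\Pi^-y_i-\sum_{i\ge j}Df^{j-i-1}\Pi^+y_i\,.
\]
So $DF_0(\mathbf x(z))$ has a right inverse of norm at most $C(z,\gamma)\,ne^{3\gamma n}$, after enlarging the constant. As $\gamma$ is arbitrary and $n=O(\ell)$, we get $\abs Q\to1$.

Now let $\Psi_s$ be the flow on $M^{2n+1}$ of the vector field
\[
 V_s=-DF_s^*\,(DF_sDF_s^*)^{-1}\partial_sF_s\,.
\]
Then $F_s\circ\Psi_s=F_0$. By \eqref{e:maps}, the operator norms of $DF_s$ and $D^2F_s$ are bounded, while $\partial_sF_s$ and its derivative are $O(\eps\ell^{3/2})$. Wherever $\beta_s\ge\eps^{1/10}$, we therefore have
\[
 \abs{V_s}\le C\beta_s^{-1}\eps\ell^{3/2}\le\eps^{4/5}\,,\qquad\abs{\operatorname{div}V_s}\le Cn\beta_s^{-4}\eps\ell^{3/2}\le\eps^{1/2}\,.
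\]
The function $\beta_s(\mathbf x)$ has Lipschitz constant $C$ in $\mathbf x$ and $C\eps\ell$ in $s$. Hence for $z\in Q$ the trajectory $\Psi_s(\mathbf x(z))$, $s\le1$, remains in this region. It moves by at most $\eps^{4/5}$, and the Jacobian of $\Psi_1$ at $\mathbf x(z)$ is $1+O(\eps^{1/2})$.

In the coordinates $(x_0,F_0)$ on the domain and $(x_0,F_1)$ on the target, $\Psi_1$ has the form $(z,y)\mapsto(\Gamma(z,y),y)$. So $\Gamma(\cdot,0)$ is a diffeomorphism of $M$ whose Jacobian is $1+O(\eps^{1/2})$ on $Q$. Let $Y_0=\Gamma(Z,0)$, and let $\mathcal G$ be the event that $Z\in Q$ and that $b_j\le\ell$ for $\abs j\le n$. The noisy orbit of $Y_0$ is $\Psi_1(\mathbf x(Z))$, and \eqref{e:dom} follows by changing variables.
\end{proof}

\subsection{Comparing values of the corrector}
The bound \eqref{e:chi} says that $\chi$ varies by $O(1)$ over distances $\eps$, and also over unit times along the flow.

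\begin{lemma}\label{l:tube}
Let $y,y'$ be random points, depending on $\eps$, whose laws have uniformly integrable densities. Suppose $\abs{y'-\Phi_sy}=O_P(\eps)$ for a random time $s$ with $\abs s\le1$. Then $\chi(y')-\chi(y)=O_P(1)$.
\end{lemma}

\begin{proof}
Let $\Omega_r(x)$ be the average of $\abs{\chi-\chi(x)}$ over the ball $B(x,r)$. Let $G(x)$ be the average of $\sup_{\abs s\le1}\abs{\chi\circ\Phi_s-\chi}$ over $B(x,\eps)$. By \eqref{e:chi} and \eqref{e:standing}, $\norm{\Omega_r}_{L^2}\le Cr/\eps$ and $\norm G_{L^2}\le C$.

If $\abs{y'-\Phi_sy}\le R\eps$, then $\Phi_sB(y,\eps)\subset B(y',R'\eps)$ with $R'=R+C$. Compare $\chi(y)$ with $\chi(y')$ through the points $w$ and $\Phi_sw$, and average over $w\in B(y,\eps)$. This gives
\[
 \abs{\chi(y')-\chi(y)}\le\Omega_\eps(y)+G(y)+(R')^m\,\Omega_{R'\eps}(y')\,.
\]
For fixed $R$ the right side is $O_P(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:transfer}]
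The integrand is bounded, so we may replace $H$ by a finite union $H_0$ of components. Let $\lambda$ be the smallest of their parameters. Put $n'=\lceil\ell/\lambda\rceil$, and apply Lemma~\ref{l:shadow} with $n=t+n'$. We work on the event $\mathcal G\cap\{Z\in H_0\}$.

The errors $w_j=Y_j-f^jZ$ satisfy
\[
 w_{j+1}=Df(f^jZ)w_j+e_j\,,\qquad\abs{e_j}\le C(\eps b_j+\eps^{8/5})\le C\eps(1+b_j)\,.
\]
Let $j$ be $0$ or $t$, and suppose $x=f^jZ$ lies in the block $P_L$ of its component. The probability that it does not is small when $L$ is large, uniformly in $j$. We solve for the stable part of $w_j$ starting from time $j-n'$, and for the unstable part starting from time $j+n'$. The definition of $K$ gives
\[
 \abs{\Pi^sw_j}+\abs{\Pi^uw_j}\le2Le^{-\lambda n'/2}\eps^{4/5}+CL\eps\sum_{\abs i\le n'}e^{-\lambda\abs i/2}(1+b_{j+i})=O_P(\eps)\,.
\]
The remaining part of $w_j$ is $sU(x)$, with $\abs s\le L\eps^{4/5}$. Since $\Phi_sx=x+sU(x)+O(s^2)$, we obtain $\abs{Y_j-\Phi_sx}=O_P(\eps)$. By \eqref{e:dom} the law of $Y_j$ on $\mathcal G$ has bounded density. So Lemma~\ref{l:tube} shows that $\chi(Y_j)-\chi(f^jZ)=O_P(1)$.

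Define $N_t$ by \eqref{e:N}, for the direction $v_\eps$, as a function of $Y_0$ and $W$. On $\mathcal G$ the sum of the first two terms in \eqref{e:N} differs from $S^\eps_t(Z)$ by at most $Ct\eps^{4/5}$. Hence $\Delta_t(Z)=N_t+O_P(1)$. Since $t\to\infty$, \eqref{e:dom} and Lemma~\ref{l:corr} give
\[
 \int_{H_0}\min\Bigl(R,\frac{\Delta_t^2}t\Bigr)\,dx\le\E\Bigl[\one_{\mathcal G}\frac{N_t^2}t\Bigr]+o(1)\le D_*+o(1)\,.\qedhere
\]
\end{proof}

\section{The oscillation of the corrector (Proposition~\ref{p:hopf})}\label{s:hopf}

It is enough to consider one component $\Lambda$. Choose a set $A\subset\Lambda\cap P_L$ of positive volume and small diameter. Let $a,b$ be independent and uniform on $A$, and put $z=[a,b]$ and $z'=\Phi_{\theta(a,b)}z$. By Lemma~\ref{l:glue}(5), these four points have absolutely continuous laws on $\Lambda$, which do not depend on $\eps$. Their images under the maps $\Phi_t$ thus have uniformly integrable densities.

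Let $n=\lceil2\ell/\lambda\rceil$. By the definition of $\Delta_n$,
\[
 \chi(b)-\chi(z')=\bigl[\chi(\Phi_nb)-\chi(\Phi_nz')\bigr]+\bigl[S^\eps_n(b)-S^\eps_n(z')\bigr]-\Delta_n(b)+\Delta_n(z')\,.
\]
Since $z'\in W^s(b)$, the second bracket is bounded and $\abs{\Phi_nb-\Phi_nz'}\le C\eps$. The first bracket is then $O_P(1)$ by Lemma~\ref{l:tube}. The last two terms are $O_P(\sqrt\ell)$ by Proposition~\ref{p:transfer}. Hence $\chi(b)-\chi(z')=O_P(\sqrt\ell)$.

The same argument, applied to the orbit segments from $\Phi_{-n}a$ to $a$ and from $\Phi_{-n}z$ to $z$, gives $\chi(a)-\chi(z)=O_P(\sqrt\ell)$. Lemma~\ref{l:tube} also gives $\chi(z)-\chi(z')=O_P(1)$. Therefore $\chi(a)-\chi(b)=O_P(\sqrt\ell)$.

Define $\bar\chi$ on $\Lambda$ to be a median of $\chi$ on $A$. Since $a$ and $b$ are independent, $\chi-\bar\chi=O_P(\sqrt\ell)$ on $A$. By \eqref{e:chi} the same holds on $\Phi_tA$ for each fixed $t$. By ergodicity, finitely many of these sets cover all of $\Lambda$ except for a set of arbitrarily small measure. This proves the proposition. \qed

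\section{Confinement or diffusive spreading (Proposition~\ref{p:dich})}\label{s:dich}

If $g$ has nonzero mean on $\Lambda$, then (b) follows from the ergodic theorem. So we assume the mean is zero.

Choose $L$ with $\abs{\Lambda\cap P_{L-1}}>0$, and a point $p$ in the support of Lebesgue measure restricted to this set. Put
\[
 A=P_L\cap\bar B(p,r)\,,\qquad A'=P_{L'}\cap\bar B(p,2r)\,.
\]
Here $L'\ge L$ depends only on $L$, and will be specified in the proof of Lemma~\ref{l:infl}. The radius $r$ is then chosen small in terms of $L$ and $L'$, so that all the brackets below are defined.

A \emph{loop} is a pair $(z,\sigma)$ with $\sigma\ge1$ and $z,\Phi_\sigma z\in A$. If $S^g_\sigma(z)$ is bounded over all loops, we will obtain (a). Otherwise we will use one loop to change the displacement of a typical orbit at a positive fraction of all times, and obtain (b).

\subsection{Inserting a loop}
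Fix a loop $(z,\sigma)$. For $x\in A'$ define
\[
 x^1=[x,z]\,,\qquad x^2=\Phi_{\sigma+\theta(x,z)}x^1\,,\qquad x^3=[x^2,x]\,.
\]
By Lemma~\ref{l:glue}, the point $x^2$ is within $Cr$ of $\Phi_\sigma z$ and lies in a block that does not depend on the loop. So $x^3$ is defined. Put
\[
 Tx=\Phi_{-\sigma-\theta(x,z)}x^3\,,\qquad\tau(x)=\sigma+\theta(x,z)+\theta(x^2,x)\,.
\]
The orbit of $Tx$ follows the past of $x$, then the loop, and then the future of $x$. To compare the two orbits, write
\[
 x_t=\Phi_tx\,,\qquad\hat x_t=\Phi_tTx\ \text{ for }t<0\,,\qquad\hat x_t=\Phi_{t+\tau(x)}Tx\ \text{ for }t\ge0\,.
\]

\begin{lemma}\label{l:T}
There is $C_0$, depending on $L$ but not on $L'$, $r$ or the loop, such that for all $x\in A$ we have $\abs{\tau(x)-\sigma}\le C_0r$, $Tx\in P_{C_0L}$, $\Phi_\sigma Tx\in P_{C_0L}$, and
\begin{gather}
 \abs{\hat x_t-x_t}\le C_0re^{-\lambda\abs t/2}\,,\qquad C_0^{-1}\le\frac{K(\hat x_t)}{K(x_t)}\le C_0\,,\label{e:T1}\\
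 \abs{S^g_{\tau(x)}(Tx)-S^g_\sigma(z)}\le C_0\norm g_{C^1}\quad\text{for all }g\in C^1(M)\,.\label{e:T2}
\end{gather}
Moreover, $T$ and $\tau$ are H\"older continuous on $A'$, and for $x\in A'$,
\begin{equation}\label{e:inv}
 x=[Tx,\Phi_\sigma Tx]\,,\qquad\tau(x)=\sigma-\theta(Tx,\Phi_\sigma Tx)\,.
\end{equation}
In particular $T$ is injective. It has a positive, H\"older continuous Jacobian $\mathcal J$, in the sense that $\abs{T(E)}=\int_E\mathcal J\,dx$ for all Borel sets $E\subset A'$.
\end{lemma}

\begin{proof}
Two applications of Lemma~\ref{l:glue} give the bounds on $\tau$ and $\abs{\hat x_t-x_t}$, the upper bounds on $K$, and the H\"older continuity. They show that the splittings at $x_t$ and $\hat x_t$ are within $Ce^{-\lambda\abs t/4}$. They also show that
\[
 \abs{\Phi_{t+\theta(x,z)}Tx-\Phi_tz}\le Cr\bigl(e^{-\lambda t/2}+e^{-\lambda(\sigma-t)/2}\bigr)\qquad(0\le t\le\sigma)\,,
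\]
which implies \eqref{e:T2}. All of this holds on $A'$ too, with constants depending on $L'$. Now Lemma~\ref{l:glue}(2) gives \eqref{e:inv}. Applying Lemma~\ref{l:glue}(3) to \eqref{e:inv} gives the lower bound in \eqref{e:T1}.

It remains to compute the Jacobian. Let $\mathcal W$ be one of the unstable discs through $A'$. On $A'\cap\mathcal W$ the quantities $x^1$, $x^2$ and $\theta(x,z)$ are constant. So $T$ is the holonomy from $A'\cap\mathcal W$ to $W^u(x^2)$, followed by a fixed time map that brings the image back into $\mathcal W$. By (P4), its Jacobian for the volume of $\mathcal W$ is $\lim_{t\to\infty}J_t(x)/J_{t+\tau(x)}(Tx)$. Multiplying by the ratio $\varrho(Tx)/\varrho(x)$ from (P3), we obtain
\[
 \ln\mathcal J(x)=\int_{-\infty}^\infty\bigl(q(x_t)-q(\hat x_t)\bigr)\,dt-\int_0^{\tau(x)}q(\Phi_tTx)\,dt\,.
\]
The first integrand is $O(e^{-\lambda\abs t/4})$. By (P1) it is H\"older in $x$, with a fixed exponent and a constant $Ce^{C\abs t}$. Interpolating between these two bounds shows that the first integral is H\"older continuous. The second is an integral over a bounded interval, and is H\"older continuous as well.
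\end{proof}

\subsection{A test function with variance of order $t$}
Define
\[
 \psi(x)=(L-K(x))_+\,(r-\abs{x-p})_+\,.
\]
This function vanishes outside $A$, and $\int_\Lambda\psi>0$. Let $\tilde\psi=(\psi/\mathcal J)\circ T^{-1}$ on $T(A')$, let $\tilde\psi=0$ elsewhere, and put $\zeta=\psi-\tilde\psi$. Since $x\in\Lambda$ if and only if $Tx\in\Lambda$, every bounded measurable function $F$ satisfies
\begin{equation}\label{e:parts}
 \int_\Lambda\zeta F\,dx=\int_{\Lambda\cap A}\psi\,(F-F\circ T)\,dx\,.
\end{equation}
The function $\zeta$ is bounded, but not continuous. The main point is that inserting one loop nevertheless has a summable effect on $\zeta$ along the rest of the orbit.

\begin{lemma}\label{l:infl}
We have
\[
 \int_A\int_{-\infty}^\infty\abs{\zeta(x_t)-\zeta(\hat x_t)}\,dt\,dx<\infty\,.
\]
\end{lemma}

\begin{proof}
Choose $L'\ge C_0L$ so that the bracket of any two nearby points of $P_{C_0^2L}$ lies in $P_{L'}$. In this proof the constants may depend on the loop.

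\emph{Step 1.} If $y,y'\in P_{L'}$ and $\abs{y-y'}\le e^{-s}$, then
\begin{equation}\label{e:mod}
 \abs{\psi(y)-\psi(y')}\le C\bigl(e^{-cs}+\one_{\{\nu(y)>cs\}}+\one_{\{\nu(y')>cs\}}\bigr)\,.
\end{equation}
Indeed, suppose both indicators vanish. Then $K(y)$ and $K(y')$ are both given by the supremum over those terms for which the sum of the two time parameters, in absolute value, is at most $cs$. By (P1) each such term is H\"older on $P_{L'}$ with constant $Ce^{Ccs}$. This gives \eqref{e:mod} when $c$ is small.

\emph{Step 2.} Define
\[
 \bar\nu=\nu\,\one_{P_{L'}}+(\nu\circ T^{-1})\,\one_{T(A')}\,.
\]
This function is integrable by Lemmas~\ref{l:nu} and~\ref{l:T}. We claim that there is $t_0>\sigma$ such that for $x\in A$ and $\abs t\ge t_0$,
\begin{equation}\label{e:zeta}
 \abs{\zeta(x_t)-\zeta(\hat x_t)}\le C\bigl(e^{-c\abs t}+\one_{\{\bar\nu(x_t)>c\abs t\}}+\one_{\{\bar\nu(\hat x_t)>c\abs t\}}\bigr)\,.
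\end{equation}
Let $y,y'$ be the points $x_t,\hat x_t$ in either order. If $\psi(y)>0$, then both points lie in $P_{L'}$ by \eqref{e:T1}. So \eqref{e:mod} gives the required bound for $\psi$.

Suppose next that $\tilde\psi(y)>0$, so that $y=Ta$ with $a\in A$. Then $y$ and $\Phi_\sigma y$ lie in $P_{C_0L}$. By \eqref{e:T1} at the times $t$ and $t+\sigma$, the points $y'$ and $\Phi_\sigma y'$ lie in $P_{C_0^2L}$. Thus $a'=[y',\Phi_\sigma y']$ lies in $P_{L'}$. By \eqref{e:inv} and Lemma~\ref{l:glue}(4), $\abs{a'-a}\le Ce^{-c\abs t}$. In particular $a'\in A'$ when $t_0$ is large.

We check that $y''=Ta'$ equals $y'$. By H\"older continuity, $\abs{y''-y'}\le Ce^{-c\abs t}$. In the past, the orbits of $y'$ and $y''$ both converge to that of $a'$ at the rate $\lambda/2$. They also do so in the future, after the time shifts $\sigma-\theta(y',\Phi_\sigma y')$ and $\sigma-\theta(y'',\Phi_\sigma y'')$. These shifts differ by at most $Ce^{-c\abs t}$. After correcting for this difference, the distance between the two orbits at time $s$ is at most
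\[
 C\min\bigl(e^{-\lambda\abs s/2},\,e^{C\abs s-c\abs t}\bigr)\,.
\]
This is below $\rho e^{-\lambda\abs s/4}$ for all $s$ when $t_0$ is large. Lemma~\ref{l:glue}(2) then gives $y'=[y'',y'']=y''$.

Hence $\tilde\psi(y)-\tilde\psi(y')=(\psi/\mathcal J)(a)-(\psi/\mathcal J)(a')$. Applying \eqref{e:mod} to $a$ and $a'$, and using that $\mathcal J$ is H\"older, completes the proof of \eqref{e:zeta}.

\emph{Step 3.} We integrate \eqref{e:zeta}. Since $\Phi_t$ preserves volume, the first indicator contributes at most $C\int\bar\nu$. For the second, and $t>0$, we first change the time variable to $t+\tau(x)$, which is a bounded shift. We then change the space variable to $Tx$, which costs a factor $\sup(1/\mathcal J)$. The contribution is at most $C(1+\int\bar\nu)$. For $t<0$ only the second change is needed.
\end{proof}

\begin{lemma}\label{l:score}
The function $\Sigma_t=\int_0^t\zeta\circ\Phi_s\,ds$ satisfies $\int_\Lambda\Sigma_t^2\,dx\le Ct$.
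\end{lemma}

\begin{proof}
By invariance of the measure and \eqref{e:parts},
\begin{align*}
 \int_\Lambda\Sigma_t^2\,dx&=\int_0^t\int_\Lambda\zeta\cdot(\Sigma_t\circ\Phi_{-s})\,dx\,ds\\
 &=\int_0^t\int_{\Lambda\cap A}\psi(x)\int_{-s}^{t-s}\bigl(\zeta(\Phi_lx)-\zeta(\Phi_lTx)\bigr)\,dl\,dx\,ds\,.
\end{align*}
The inner integral is at most $2\tau(x)\norm\zeta_{L^\infty}+\int_{-\infty}^\infty\abs{\zeta(x_l)-\zeta(\hat x_l)}\,dl$ in modulus. Now apply Lemma~\ref{l:infl}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:dich}}
Suppose first that $S^g_\sigma(z)$ is bounded over all loops. Almost every orbit in $\Lambda$ visits $A$ at arbitrarily large times. For such orbits
\[
 h(x)=\limsup_{t\to\infty,\ \Phi_tx\in A}S^g_t(x)
\]
is finite, and $h(x)=S^g_s(x)+h(\Phi_sx)$ for all $s$. This is (a).

Otherwise, after replacing $g$ by $-g$ if necessary, there is a loop with $S^g_\sigma(z)$ as large as we like. We will fix it below. Write $t=t_j$ and $S=S^{g_j}$. Inserting the loop delays the rest of the orbit, and so changes the end of the integral $S_t$. To remove this effect we average over the final time. Put $w=\lfloor t^{1/4}\rfloor$ and
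\[
 \bar S=\frac1w\int_{t+w}^{t+2w}S_l\,dl\,,\qquad\text{so that}\quad\abs{\bar S-S_t}\le Cw\,.
\]

Let $x\in A$ and $0\le s<t$, and put $y=\Phi_{-s}x$ and $y'=\Phi_{-s}Tx$. For large $j$ we have $w\ge\sigma+1\ge\tau(x)$. Then \eqref{e:T1} and \eqref{e:T2} give, for $l\ge t+w$,
\[
 \bigl|S_l(y')-S_{l-\tau(x)}(y)-S_\sigma(z)\bigr|\le C_1\,,
\]
where $C_1$ depends on $L$ and $\norm g_{C^1}$, but not on the loop. We fix a loop with $S^g_\sigma(z)>C_1+2$. Also,
\[
 \frac1w\int_{t+w}^{t+2w}\bigl(S_l-S_{l-\tau(x)}\bigr)(y)\,dl=\frac{\tau(x)}w\,S_w(\Phi_{t+w}y)+O\Bigl(\frac{\sigma^2}w\Bigr)\,.
\]
Let $G$ be the set of $y\in\Lambda$ with $\abs{S_w(\Phi_{t+w}y)}\le w/(2\sigma+2)$. Since $g$ has mean zero on $\Lambda$ and $g_j\to g$, the ergodic theorem gives $\abs{\Lambda\setminus G}\to0$. For large $j$ the last two displays show that
\begin{equation}\label{e:gain}
 \bar S(y')-\bar S(y)\ge1\ \text{ if }y\in G\,,\qquad\bar S(y')-\bar S(y)\ge-C\ \text{ for all }y\,.
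\end{equation}

Let $F$ be the function $\bar S/\sqrt t$ truncated to the interval $[-2\delta,2\delta]$, and let $E=\{y\in\Lambda:\abs{S_t(y)}\le\delta\sqrt t\}$. For large $j$, \eqref{e:gain} implies
\[
 F(y')-F(y)\ge t^{-1/2}\bigl(\one_{E\cap G}(y)-C\one_{\Lambda\setminus G}(y)\bigr)\qquad(y\in\Lambda)\,.
\]
Using \eqref{e:parts} and then changing variables from $x$ to $y$, we obtain
\begin{align*}
 -\int_\Lambda F\,\Sigma_t\,dx&=\int_0^t\int_{\Lambda\cap A}\psi(x)\bigl(F(\Phi_{-s}Tx)-F(\Phi_{-s}x)\bigr)\,dx\,ds\\
 &\ge\sqrt t\int_\Lambda\bigl(\one_{E\cap G}-C\one_{\Lambda\setminus G}\bigr)(y)\,\Bigl(\frac1t\int_0^t\psi(\Phi_sy)\,ds\Bigr)\,dy\,.
\end{align*}
The time average converges in $L^1(\Lambda)$ to the mean $\bar\psi>0$ of $\psi$ on $\Lambda$. So the right side is $\sqrt t\,(\bar\psi\abs E+o(1))$. By Lemma~\ref{l:score} the left side is at most $C\delta\sqrt t$. Hence $\limsup\abs E\le C\delta$, which is (b). \qed

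\section{Ruling out confinement (Corollary~\ref{c:ergodic} and Theorem~\ref{t:std})}\label{s:conf}

We lift the dynamics to $\R^m$. In both settings there is a nonzero vector $\tilde v\in\R^m$ with
\[
 S_t(x)=\tilde v\cdot(\Phi_tx-x)\,.
\]
For a steady mean zero flow $\tilde v=v$, and the same holds for the standard map with $v=(0,1)$. For a time periodic flow with mean $\bar u$ we have $\tilde v=(v,-v\cdot\bar u)$.

Suppose $v\neq0$ is confined, and let $\Lambda$ be a component of $H$ with preimage $\tilde\Lambda\subset\R^m$. Then alternative (a) of Proposition~\ref{p:dich} holds. So the function $\Theta(x)=\tilde v\cdot x+h(x)$ on $\tilde\Lambda$ is invariant, and
\begin{equation}\label{e:Theta}
 \Theta(x+n)=\Theta(x)+\tilde v\cdot n\qquad(n\in\Z^m)\,.
\end{equation}

\begin{lemma}\label{l:rigid}
There is an invariant, periodic set $\mathcal Y\subset\tilde\Lambda$ of full measure with the following property. If $y,y'\in\mathcal Y$ and $\abs{\Phi_ty-\Phi_ty'}\to0$ as $t\to\infty$ or as $t\to-\infty$, then $\Theta(y)=\Theta(y')$.
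\end{lemma}

\begin{proof}
By Lusin's theorem, $h$ is continuous on a compact set $Q\subset\Lambda$ with $\abs Q>\abs\Lambda/2$. Let $\mathcal Y$ consist of the points whose projected orbits visit $Q$ with frequency greater than $1/2$, in both directions of time. Two such orbits are in $Q$ simultaneously at arbitrarily large times of either sign. Along these times $\Theta(y)-\Theta(y')=\Theta(\Phi_ty)-\Theta(\Phi_ty')\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ergodic}]
The invariant set in the hypothesis is a component $\Lambda$. By Theorem~\ref{t:main} it suffices to show that no $v\ne0$ is confined. Suppose one is, and define $\Theta$ as above.

Let $A\subset\tilde\Lambda$ be a lift of a subset of $\Lambda\cap P_L$ with positive volume and small diameter. For almost all $a,b\in A$, Lemmas~\ref{l:glue}(5) and~\ref{l:rigid} give $\Theta(a)=\Theta([a,b])=\Theta(b)$. So we may assume $\Theta=0$ almost everywhere on $A$. Almost every orbit in $\tilde\Lambda$ meets $A+\Z^m$. By \eqref{e:Theta}, $\Theta$ then takes its values in the group $\mathbb G=\tilde v\cdot\Z^m$.

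This group is free abelian of positive rank, so $\mathbb G/2\mathbb G$ is nontrivial. By \eqref{e:Theta}, $\Theta$ modulo $2\mathbb G$ is a nonconstant invariant function on $\tilde\Lambda/2\Z^m$. This contradicts ergodicity.
\end{proof}

For the standard map we use the coordinates $(x,y)=(q,q-p)$, in which
\[
 f(x,y)=(V(x)-y,\,x)\,,\qquad V(x)=2x+k\sin2\pi x\,,\qquad\tilde v=(1,-1)\,.
\]
Exchanging $x$ and $y$ conjugates $f$ to $f^{-1}$. We first show that a large exponent produces long unstable manifolds. Obata \cite{Oba} used arguments of this kind to study the measure of maximal entropy.

\begin{lemma}\label{l:long}
Let $k$ be sufficiently large, and suppose the positive exponent on $\Lambda$ exceeds $0.99\ln k$. Then for almost every $w\in\Lambda$, the global unstable manifold of some iterate of $w$ contains the graph of a function of $x$, over an interval of length $10$, with slope at most $1/100$.
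\end{lemma}

\begin{proof}
In this proof $C$ is an absolute constant. Let $\mu_j=\norm{Df^{-j}|_{E^u(w)}}$. The sequence $k^{0.99j}\mu_j$ tends to zero exponentially. Replacing $w$ by the preimage at which this sequence is largest, we may assume
\[
 (7k)^{-j}\le\mu_j\le k^{-0.99j}\qquad(j\ge0)\,.
\]
Put $r=k^{-1/10}$. Take a large $N$ such that $f^{-N}w$ lies in a fixed block. Let $\gamma_N\colon[0,r]\to W^u(f^{-N}w)$ start at $f^{-N}w$ and have constant speed $\mu_N$, and put $\gamma_j=f^{N-j}\gamma_N$. We show by downward induction that
\begin{equation}\label{e:speed}
 \mu_j/2\le\abs{\gamma_j'(s)}\le2\mu_j\qquad(0\le s\le r,\ 0\le j\le N)\,.
\end{equation}

Assume this for all indices from $j\ge1$ to $N$, and let $a_i=\abs{\gamma_i'(0)\times\gamma_i'(s)}$. The curvature of $\gamma_N$ is bounded independently of $N$, so $a_N\le rk^{-2-2.97N}$ when $N$ is large. Since $\det Df=1$ and only the entry $V'(x)$ of $Df$ varies, $a_{i-1}\le a_i+Ckr\mu_i^3$ for $i>j$. Hence $a_j\le Crk^{-1.97-2.97j}$.

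It follows that the tangent lines of $\gamma_j$ at $0$ and $s$ make an angle of at most $Ca_j/\mu_j^2\le rk^{-0.95j}$. The corresponding points are within $2rk^{-0.99j}$ of each other. So the factors by which $f$ stretches $\gamma_j$ at these two points differ by at most $Crk^{1-0.95j}$. The factor at $0$ is $\mu_{j-1}/\mu_j\ge k^{1-0.02j}$. The ratio of the two factors is thus $1+O(rk^{-0.93j})$. Multiplying these ratios over the indices from $j$ to $N$ proves \eqref{e:speed} for $j-1$.

The curve $\gamma_0$ therefore has length at least $r/2$, and $f$ stretches $\gamma_1$ everywhere by at least $k^{0.98}/2$. Since $Df(a,b)=(V'a-b,a)$, the slope of $\gamma_0$ is at most $3k^{-0.98}$. So $\gamma_0$ contains a graph over an interval of length $r/12$ at distance at least $r/12$ from the zeros of $\cos2\pi x$. On this interval $\abs{V'}\ge kr+1$. The image of this graph under $f$ has slope at most $1/(kr)$, and horizontal length at least $kr^2/12=k^{0.8}/12$.
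\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:std}]
Let $\Lambda$ be a component whose exponent exceeds $0.99\ln k$. By Theorem~\ref{t:main} it suffices to show that the momentum is not confined. Suppose it is, and define $\Theta$ and $\mathcal Y$ as above.

For almost all $w,w'\in\tilde\Lambda$ the following holds: if the global unstable manifold of $w$ meets the global stable manifold of $w'$ transversally, then $\Theta(w)=\Theta(w')$. This is Hopf's argument, as in \cite{HHTU}. Indeed, by (P3), almost every point of the unstable manifold of $w$ lies in $\mathcal Y$. Also by (P3), for some $L$, every neighborhood of $w'$ in $W^u(w')$ contains a set of positive length of points $y\in\mathcal Y$ that project to $P_L$. The stable manifolds of these points cross the unstable manifold of $w$, and by (P4) they do so in a set of positive length. So one of the crossing points $y'$ lies in $\mathcal Y$. Lemma~\ref{l:rigid} gives $\Theta(w)=\Theta(y')=\Theta(y)=\Theta(w')$.

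By Lemma~\ref{l:long} there is a typical point $w$ whose unstable manifold contains a nearly horizontal graph of length $10$. By the symmetry between $f$ and $f^{-1}$, there is a typical point $w'$ whose stable manifold contains a nearly vertical graph of length $10$. For a suitable $n\in\Z^2$, the first graph crosses the translates of the second by both $n$ and $n+(1,0)$, transversally. Hence
\[
 \Theta(w'+n)=\Theta(w)=\Theta\bigl(w'+n+(1,0)\bigr)\,.
\]
This contradicts \eqref{e:Theta}, since $\tilde v\cdot(1,0)=1$.
\end{proof}

\end{document}
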